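\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\td}{td}

\begin{document}
\title[Vinogradov subsystems in function fields]{The main conjecture for Vinogradov subsystems in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\le k_1<\ldots<k_r=k$ with $r\ge2$, and let $\F_q$ be a fixed finite field of characteristic exceeding $k$, with $q$ large in terms of $k$. For all $s>0$ and $\eps>0$, we prove that
\[
\int_{\mathbb T^r}\biggl|\sum_{\deg x<n}e(\alpha_1x^{k_1}+\ldots+\alpha_rx^{k_r})\biggr|^{2s}\dd\boldsymbol\alpha
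\ll N^\eps\bigl(N^s+N^{2s-(k_1+\ldots+k_r)}\bigr),
\]
where $N=q^n$. Thus the main conjecture holds in $\F_q[t]$ for every Vinogradov subsystem with at least two equations. We also obtain an asymptotic formula for each even moment below the critical one.
\end{abstract}

\maketitle

\section{Introduction}
We prove the main conjecture in $\F_q[t]$ for Vinogradov systems from which an arbitrary set of equations has been removed, provided that two remain and that $q$ is large. Let $\mathbb O=\F_q[t]$, let $\mathbb T$ be the open unit ball of $\F_q((1/t))$ with its Haar probability measure, and let $e(\cdot)$ be the standard additive character (see \cite[\S6]{Woo2026}). Write $V_n$ for the set of polynomials of degree less than $n$, and put $N=q^n$. Given exponents $1\le k_1<\ldots<k_r=k$, put
\[
K=k_1+\ldots+k_r\quad\text{and}\quad \gamma(x)=(x^{k_1},\ldots,x^{k_r}),
\]
and define
\[
I_s(n)=\int_{\mathbb T^r}\biggl|\sum_{x\in V_n}e(\boldsymbol\alpha\cdot\gamma(x))\biggr|^{2s}\dd\boldsymbol\alpha .
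\]

\begin{theorem}\label{t1}
There is a number $q_0(k)$ with the following property. Suppose that $r\ge2$, that $q\ge q_0(k)$ and that ${\rm ch}(\F_q)>k$. Then for all $s>0$ and $\eps>0$, one has
\begin{equation}\label{1.1}
I_s(n)\ll N^\eps\bigl(N^s+N^{2s-K}\bigr).
\end{equation}
\end{theorem}

Here $q$ is fixed, and $q_0(k)$ depends on neither $s$ nor $\eps$. For $s\in\mathbb N$, the mean value $I_s(n)$ is the number of solutions in $V_n$ of
\begin{equation}\label{1.2}
\gamma(x_1)+\ldots+\gamma(x_s)-\gamma(x_{s+1})-\ldots-\gamma(x_{2s})=0.
\end{equation}
The diagonal solutions and a neighbourhood of $\boldsymbol\alpha=\mathbf 0$ show that $I_s(n)\gg N^s+N^{2s-K}$, so that neither exponent in \eqref{1.1} can be reduced.

For the complete system, with exponents $1,\ldots,k$, the integer analogue of \eqref{1.1} is due to Bourgain, Demeter and Guth \cite{BDG2016} and to Wooley \cite{Woo2016,Woo2019}, and \eqref{1.1} itself is \cite[Corollary 17.3]{Woo2019}. For general exponents, these methods reach the ranges $s\le r(r+1)/2$ and $s\ge k(k+1)/2$. Brandes and Wooley \cite{BW2017} studied the omission of a single equation, and Wooley \cite{Woo2026} has now settled the case in which that equation is the linear one, in function fields as well as in $\mathbb Z$. He raises the problem of omitting an equation of degree $d>1$, and explains why his method cannot solve it. Theorem \ref{t1} contains an answer in $\F_q[t]$.

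\begin{corollary}\label{c1}
Suppose that $k\ge3$ and $1\le d\le k$, and let $q$ be as in Theorem \ref{t1}. Then for all $s>0$ and $\eps>0$, one has
\[
\int_{\mathbb T^{k-1}}\biggl|\sum_{x\in V_n}e\Bigl(\sum_{\substack{1\le l\le k\\ l\ne d}}\alpha_lx^l\Bigr)\biggr|^{2s}\dd\boldsymbol\alpha
\ll N^\eps\bigl(N^s+N^{2s-(k^2+k-2d)/2}\bigr).
\]
\end{corollary}

Over $\mathbb Z$, the first case $(k,d)=(3,2)$ is the open problem of the eighth moment of $\sum e(\alpha x^3+\beta x)$, for which see \cite{Mal2026}.

Below the critical exponent we can say more. Let $T_s(n)$ count the solutions of \eqref{1.2} in which the $2s$ terms cancel in pairs.

\begin{theorem}\label{t2}
Suppose that $k\ge3$, and assume the hypotheses of Theorem \ref{t1}. There is a number $\kappa=\kappa(k)>0$ such that, for every integer $s$ with $1\le s<K$, one has
\[
I_s(n)=T_s(n)+O(N^{s-\kappa}).
\]
\end{theorem}

In particular, one has $I_s(n)\sim s!N^s$ in this range whenever two of the exponents are consecutive.

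For a single $k$-th power, Sawin \cite{Saw2024}, following Pugin, and Hase-Liu \cite{HL2026} have used algebraic geometry to surpass the consequences of Vinogradov's mean value theorem. The latter obtains the asymptotic formula in Waring's problem with more than $2k$ variables, when $q$ and the characteristic are large. Geometric estimates of this kind carry a factor $C^n$, coming from a degree or a Betti number. This is a fixed power of $N$, and at $s=K$ there is nothing to absorb it. We therefore divide the solutions into two classes. Those with an atypical tangent space lie on varieties of small enough dimension that the loss is harmless. The others are counted by a determinant argument in which no such factor arises.

In \S2 we study lines on the variety \eqref{1.2} with $s=K$. In \S3 we degenerate an arbitrary large family of solutions to chains of lines, and show that its general member is diagonal or has a typical tangent space. Breaking rational curves into lines is a familiar device (see \cite{HRS2004}), and the conclusion is in the spirit of work of Lehmann, Riedl and Tanimoto \cite{LRT2023} in characteristic zero. In \S4 we bound the number of solutions of a general system in terms of the dimension of its tangent spaces. That argument combines the determinant method of Bombieri and Pila \cite{BP1989} with multiplicities, as in Roth's theorem. Its use of many derivatives, and the harmonic series on which it turns, are modelled on the jet differentials of Green, Griffiths and Demailly \cite{Dem2011} and on the hidden derivatives of \cite{BCPZZ2026}. Theorem \ref{t1} is proved in \S5 and Theorem \ref{t2} in \S6, while \S7 records what the method leaves open.

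The case $k=2$ of Theorem \ref{t1} is the complete quadratic system, so we assume throughout that $k\ge3$ and $r\ge2$. Thus $K\ge k+r-1$. Implicit constants may depend on $q$, $k$, $s$ and $\eps$, but $C$ denotes a constant independent of $q$ and $n$. The degree of an algebraic set is the sum of the degrees of its components. We use three standard facts (see \cite{Hei1983} for the theory of degree). A set cut out by equations of degree at most $k$ in $H$ variables has degree at most $k^H$. Degree does not increase on passing to the closure of a linear projection. Finally, a set of degree $D$ and dimension $d$ has at most $D|S|^d$ points with all coordinates in a finite set $S$.

\section{Lines on a diagonal variety}
Let $\F$ be the algebraic closure of $\F_q$, and let $\Omega$ be an algebraically closed field containing $\F$. We write $\td(z/F)$ for the transcendence degree of $F(z)$ over $F$. Fix signs $\eta_i\in\{\pm1\}$, and put
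\[
\Sigma(\mathbf x)=\eta_1\gamma(x_1)+\ldots+\eta_{2K}\gamma(x_{2K}).
\]
Let $G$ be the finite group of $\zeta\in\F^\times$ with $\zeta^{k_1}=\ldots=\zeta^{k_r}$. A \emph{pairing} $\sigma$ is a partition of the indices into pairs $(i,j)$, each equipped with an element $\zeta\in G$ satisfying $\eta_i+\eta_j\zeta^k=0$. The equations $x_j=\zeta x_i$ define a linear space $D_\sigma$ of dimension $K$ on which $\Sigma$ vanishes. We use the same name for the corresponding space of polynomial vectors.

Let $E$ be the space of $r$-tuples of polynomials in $\Omega[\tau]$ whose $j$-th entry has degree less than $k_j$. Then $\dim E=K$, and $E$ contains the vectors
\[
u(y,z)=\gamma'(y+z\tau)\quad\text{and}\quad g(y,z)=\tau^{-1}\bigl(\gamma(y+z\tau)-\gamma(y)\bigr).
\]
Note that $\partial g/\partial z=u$. Given $\mathbf y$ and a set of indices $J$, let $E_J(\mathbf y)$ be the span of the vectors $u(y_i,w)$ with $i\in J$ and $w\in\Omega$.

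If $\alpha$ is a non-zero linear form on $E$, then $\alpha(u(y,w))$ is a non-zero polynomial of degree less than $k$. Hence, when $E_J(\mathbf y)\ne E$, the $y_i$ with $i\in J$ take fewer than $k$ values. Also, one has $\dim E_J(\mathbf y)\ge k$ as soon as one of these values is non-zero. It follows that
\begin{equation}\label{2.1}
\td(\mathbf y_J/\F)\le\dim E_J(\mathbf y)-1\quad\text{whenever $J\ne\emptyset$ and $E_J(\mathbf y)\ne E$.}
\end{equation}

\begin{lemma}\label{l2.1}
Let $F\subseteq\Omega$ be algebraically closed, and let $y_i\in F$ and $z_i\in\Omega$ $(i\in I)$. If $\sum_{i\in I}\eta_ig(y_i,z_i)$ has coefficients in $F$, then
\[
\td(\mathbf z_I/F)\le\tfrac12|I|+\max_{J\subseteq I}\bigl(\tfrac12|J|-\dim E_J(\mathbf y)\bigr).
\]
\end{lemma}

\begin{proof}
We use induction on $|I|$. Let $U$ be the span of the $u(y_i,z_i)$, and let $J$ be the set of $i$ with $E_{\{i\}}(\mathbf y)\subseteq U$. If $J=I$, then $U=E_I(\mathbf y)$, and the Jacobian criterion gives $\td(\mathbf z_I/F)\le|I|-\dim E_I(\mathbf y)$, as required.

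Otherwise, put $I'=I\setminus J$, and choose a linear form $\alpha$ that vanishes on $U$ but on no $E_{\{i\}}(\mathbf y)$ with $i\in I'$. Let $Y$ be the Zariski closure over $F$ of $\mathbf z_{I'}$. Viewed as a variety over $\Omega$, it is smooth at $\mathbf z_{I'}$. For $i\in J$ the polynomial $\alpha(g(y_i,w))$ has zero derivative and degree at most $k$, and so is constant. Hence
\[
f(\mathbf w)=\sum_{i\in I'}\eta_i\alpha(g(y_i,w_i))
\]
is constant on $Y$. Moreover $f$ has finitely many critical points, one of which is $\mathbf z_{I'}$. Near this point, write $f-f(\mathbf z_{I'})=h_1f_1+\ldots+h_cf_c$, where $c$ is the codimension of $Y$ and the $h_a$ are local equations for $Y$. On $Y$ one has ${\rm d}f=\sum f_a\dd h_a$. Thus the $c$ equations $f_a=0$ define $\mathbf z_{I'}$ as an isolated point of $Y$, whence $\dim Y\le c$. We conclude that $\td(\mathbf z_{I'}/F)\le\frac12|I'|$. It remains to apply the inductive hypothesis to $\mathbf z_J$ over the algebraic closure of $F(\mathbf z_{I'})$.
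\end{proof}

A \emph{link} is a pair $\mathbf y,\mathbf z\in\Omega^{2K}$ with $\Sigma(\mathbf y+\mathbf z\tau)=0$. It satisfies $\sum\eta_ig(y_i,z_i)=0$, and by homogeneity its reverse $(\mathbf z,\mathbf y)$ is also a link. Put
\[
e^+=\td(\mathbf z/\F(\mathbf y))\quad\text{and}\quad e^-=\td(\mathbf y/\F(\mathbf z)).
\]
We call the link \emph{tight} when $e^++e^-=2K$.

\begin{lemma}\label{l2.2}
Every link satisfies $e^++e^-\le2K$. A tight link has the following properties.
\begin{enumerate}
\item[(i)] One has $e^+=e^-=K$.
\item[(ii)] One has $|J|\le2\dim E_J(\mathbf y)$ for all $J$, with equality only when $|J|$ is $0$ or $2K$.
\item[(iii)] All of the $y_i$ and $z_i$ are non-zero.
\item[(iv)] For each pairing $\sigma$, one has $\mathbf y\in D_\sigma$ if and only if $\mathbf z\in D_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi^+$ be the maximum of $\frac12|J|-\dim E_J(\mathbf y)$ over non-empty $J$ with $E_J(\mathbf y)\ne E$, and define $\xi^-$ likewise from $\mathbf z$. For every other $J$ this expression is at most $0$, so Lemma \ref{l2.1} gives
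\begin{equation}\label{2.2}
e^\pm\le K+\max\{0,\xi^\pm\}.
\end{equation}
Next take $J$ attaining $\xi^-$. We apply \eqref{2.1} to $\mathbf z_J$, and Lemma \ref{l2.1} to the remaining coordinates of $\mathbf z$ over the algebraic closure of $\F(\mathbf y,\mathbf z_J)$. This argument and its reverse show that
\begin{equation}\label{2.3}
e^\pm\le K-1-\xi^\mp+\max\{0,\xi^\pm\}.
\end{equation}
If both of $\xi^\pm$ are non-negative, we add the two bounds \eqref{2.3}. If just one is non-negative, we add one bound from each of \eqref{2.2} and \eqref{2.3}. In either case $e^++e^-\le2K-1$. If both are negative, then $e^\pm\le K$ by \eqref{2.2}. This proves the first assertion, together with (i) and (ii).

If $z_i=0$, then (ii) and Lemma \ref{l2.1} give $e^+\le\frac12(2K-1)$, and so (iii) holds. Finally, if $\mathbf y\in D_\sigma$, then by (i) it is a generic point of $D_\sigma$ over $\F(\mathbf z)$. Hence, for each pair of $\sigma$, the polynomial $(w+z_i\tau)^k-(w+\zeta^{-1}z_j\tau)^k$ is independent of $w$. Thus $z_j=\zeta z_i$, and (iv) follows by symmetry.
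\end{proof}

\begin{lemma}\label{l2.3}
For a tight link, the vectors $u(y_i,z_i)$ span $E$. Suppose further that $F$ is algebraically closed, that $\mathbf y\in F^{2K}$ and $\td(\mathbf z/F)=K$, and that $\alpha$ is a linear form on $E$ with $\alpha(u(y_i,z_i))\in F$ for all $i$. Then either $\alpha$ factors through evaluation at $\tau=0$, or $\td(\alpha/F)=K$.
\end{lemma}

\begin{proof}
Let $J$ be the set of $i$ for which $\alpha(u(y_i,w))$ is independent of $w$. The restriction of $\alpha$ to $E_J(\mathbf y)$ is defined over $F$, and the $z_i$ with $i\notin J$ are algebraic over $F(\alpha)$. By Lemmata \ref{l2.1} and \ref{l2.2}(ii), therefore, one has
\[
K\le\td(\alpha,\mathbf z/F)\le\td(\alpha/F)+\tfrac12|J|\le K-\dim E_J(\mathbf y)+\tfrac12|J|\le K.
\]
So $|J|$ is $0$ or $2K$. In the first case $\td(\alpha/F)=K$. In the second, the vectors $u(y_i,w)$ span $E$, and $\alpha$ takes the same value on $u(y_i,w)$ as on its constant term $u(y_i,0)$.

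The displayed relation also shows that $\alpha$ is algebraic over $F(\mathbf z)$. Take $F$ to be the algebraic closure of $\F(\mathbf y)$. If a non-zero form annihilated every $u(y_i,z_i)$, then its product with a new transcendental would contradict this conclusion.
\end{proof}

We call a tight link \emph{special} if the alternative $\td(\alpha/F)=K$ occurs for some such $F$ and $\alpha$. The $z_i$ are then algebraic functions of $\alpha$, and we distinguish them by their ramification.

\begin{lemma}\label{l2.4}
Let $F$ be algebraically closed, let $y_1,\ldots,y_h\in F^\times$ lie in distinct cosets of $G$, and suppose that $\td(\alpha/F)=K$. Let $\omega_b\in F$, and let $z_b$ be a root of
\[
P_b(w)=\alpha(u(y_b,w))-\omega_b\quad(1\le b\le h).
\]
Then for each $a$ there is a valuation of $F(\alpha,\mathbf z)$, trivial on $F$, with the following properties. The elements $\alpha$ and $\mathbf z$ are integral, and $P_b'(z_b)$ is a unit for $b\ne a$. The residue $(\bar\alpha,\bar z_a)$ is a generic point of the variety of pairs $(\alpha,w)$ with $P_a(w)=P_a'(w)=0$.
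\end{lemma}

\begin{proof}
The quantities $P_a(w)+\omega_a$ and $P_a'(w)$, and the common leading coefficient of the $P_b$, are the values of $\alpha$ on three vectors vanishing at $\tau=0$ to the distinct orders $0$, $1$ and $k-1$. These vectors are independent for every $w$. So the variety $P_a(w)=0$ is smooth and irreducible, with generic point $(\alpha,z_a)$, and $P_a'(w)=0$ defines an irreducible divisor on it. Extend the valuation of this divisor to $F(\alpha,\mathbf z)$. The leading coefficient is a unit, so every $z_b$ is integral, and $\td(\bar\alpha/F)=K-1$.

Suppose that $\bar z_b$ is a multiple root of $\bar P_b$. Both $\bar z_a$ and $\bar z_b$ have degree less than $k$ over $F(\bar\alpha)$, and hence are separable. Applying any $F$-derivation $\partial$ of $F(\bar\alpha)$ to the equations they satisfy, we find that $\partial\bar\alpha$ annihilates $u(y_a,\bar z_a)$ and $u(y_b,\bar z_b)$. The forms $\partial\bar\alpha$ span a space of dimension $K-1$, so these two vectors are proportional. Their last entries show that $y_b+\bar z_b\tau=\zeta(y_a+\bar z_a\tau)$ for a scalar $\zeta$, and the other entries show that $\zeta\in G$. Hence $b=a$.
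\end{proof}

\begin{lemma}\label{l2.5}
If a link $(\mathbf y,\mathbf z)$ and its reverse are both special, then $\mathbf y\in D_\sigma$ for some $\sigma$.
\end{lemma}

\begin{proof}
Let $F'$ and $\beta$ be the field and form attached to the reverse link. Suppose that $y_j=\zeta y_i$ with $\zeta\in G$. If $z_j\ne\zeta z_i$, then $u(z_i,y_i)$ and $u(z_j,y_j)$ are independent, and so $\beta$ satisfies two independent linear equations over $F'(y_i)$. This gives $\td(\beta/F')\le K-1$, which is false. Hence $z_j=\zeta z_i$.

Now group the indices into classes according to the coset $Gy_i$, and choose a representative $a$ in each class. Then $\sum_a\lambda_ag(y_a,z_a)=0$, where $\lambda_a$ is the sum of $\eta_i(y_i/y_a)^k$ over the class of $a$. Let $F$ and $\alpha$ be attached to $(\mathbf y,\mathbf z)$, and write $u_a=u(y_a,z_a)$. Differentiating with respect to a coordinate of $\alpha$, we obtain
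\[
\sum_a\lambda_a\frac{(\partial\alpha)(u_a)}{P_a'(z_a)}\,u_a=0.
\]
We choose the coordinate so that $(\partial\alpha)(u_a)=ky_a^{k-1}$. For the valuation attached to $a$ in Lemma \ref{l2.4}, only the term indexed by $a$ can have a pole, and hence $\lambda_a=0$. So every class has at least two members. There are at least $\td(\mathbf z/F)=K$ classes, and therefore they form a pairing.
\end{proof}

\section{Degenerating to chains of lines}
Put $L=4K+1$. A \emph{window} is a sequence $\mathbf y_0,\ldots,\mathbf y_L$ in which each $(\mathbf y_l,\mathbf y_{l+1})$ is a tight link, and
\begin{equation}\label{3.1}
\td(\mathbf y_{l+1}/\F(\mathbf y_0,\ldots,\mathbf y_l))=\td(\mathbf y_l/\F(\mathbf y_{l+1},\ldots,\mathbf y_L))=K.
\end{equation}
We attach to it linear systems, in unknowns $\mathbf v_0,\ldots,\mathbf v_L\in\Omega^{2K}$, of the shape
\begin{equation}\label{3.2}
\sum_{i=1}^{2K}(v_{l,i}+v_{l+1,i}\tau)u_{l,i}=0\quad(0\le l<L).
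\end{equation}
Write $Y_{l,i}=y_{l,i}+y_{l+1,i}\tau$. The \emph{tangent system} has $u_{l,i}=\eta_i\gamma'(Y_{l,i})$.

Suppose next that the window lies in $D_\sigma$, and let $a$ run over the first members of the pairs of $\sigma$. By Lemma \ref{l2.3}, the $K$ vectors $\gamma'(Y_{l,a})$ form a basis of $E$. Given non-zero vectors $\mathbf m_0,\ldots,\mathbf m_L\in\Omega^K$ with
\begin{equation}\label{3.3}
\sum_a\eta_a(m_{l,a}+m_{l+1,a}\tau)\gamma'(Y_{l,a})=0\quad(0\le l<L),
\end{equation}
we obtain a \emph{normal system} by taking for the $u_{l,i}$ the $2K$ vectors
\[
\eta_a\gamma'(Y_{l,a})\quad\text{and}\quad\eta_a(m_{l,a}+m_{l+1,a}\tau)\gamma''(Y_{l,a}).
\]
A system \eqref{3.2} is \emph{flexible} if, among its solutions with $\mathbf v_0=\mathbf 0$, the vector $\mathbf v_L$ fills a space of dimension $2K-r$.

\begin{lemma}\label{l3.1}
A window either has a flexible tangent system or lies in some $D_\sigma$. Every normal system is flexible.
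\end{lemma}

\begin{proof}
In both systems the $u_{l,i}$ span $E$, and the top coefficients of $u_{l,i}$ are the constant terms of $u_{l+1,i}$. The extreme coefficients in \eqref{3.2} thus confine $\mathbf v_l$ to a space $T_l$ of dimension $2K-r$. The solutions of the $l$-th equation project onto both $T_l$ and $T_{l+1}$, each projection having as kernel a copy of the $K$-dimensional space $N_l=\{\mathbf v:\sum v_iu_{l,i}=0\}$. Flexibility therefore means that the solutions of \eqref{3.2} project onto $T_0\times T_L$, and this is unaffected by reversing the window.

Let $R_l\subseteq T_l$ be the set of values of $\mathbf v_l$ when $\mathbf v_0=\mathbf 0$. It is determined by the first $l$ equations, and $\dim R_{l+1}=\dim(R_l+N_l)$. Suppose that the system is not flexible. Then $R_l\ne T_l$ for all $l$, and $N_l\subseteq R_l$ for all but at most $2K$ values of $l$. Consider such an $l$, and let $F$ be an algebraically closed field over which $R_l$ and $T_l$ are defined. Some linear form over $F$ vanishes on $R_l$ but not on $T_l$. As it vanishes on $N_l$, there is a linear form $\alpha$ on $E$ with
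\begin{equation}\label{3.4}
\alpha(u_{l,i})\in F\quad(1\le i\le2K),
\end{equation}
and $\alpha$ does not factor through evaluation at $\tau=0$.

For the tangent system, take $F$ to be the algebraic closure of $\F(\mathbf y_0,\ldots,\mathbf y_l)$. By \eqref{3.1} and Lemma \ref{l2.3}, all but $2K$ of the links are special. The same is true of their reverses. Since $L>4K$, the first assertion follows from Lemmata \ref{l2.5} and \ref{l2.2}(iv).

For a normal system, take $F$ to be the algebraic closure of $\F(\mathbf m_0,\mathbf y_0,\ldots,\mathbf y_l)$. It contains $\mathbf m_1,\ldots,\mathbf m_l$, by \eqref{3.3}. Since $\td(\mathbf m_0/\F)\le K$, one has $\td(\mathbf y_{l+1}/F)=K$ for all but $K$ values of $l$. So for some $l$ we have \eqref{3.4} with $\td(\alpha/F)=K$. The $y_{l,a}$ are algebraically independent over $\F$, and hence Lemma \ref{l2.4} applies with $z_a=y_{l+1,a}$. In its notation, \eqref{3.4} shows that
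\begin{equation}\label{3.5}
m_{l,b}\,\alpha(\gamma''(Y_{l,b}))+m_{l+1,b}P_b'(z_b)\in F
\end{equation}
for all $b$. Choose $a$ with $m_{l,a}\ne0$, and take the associated valuation. By \eqref{3.5} each $m_{l+1,b}$ with $b\ne a$ is integral, and then by \eqref{3.3} so is $m_{l+1,a}$. Reducing \eqref{3.5} with $b=a$, we deduce that $\bar\alpha(\gamma''(Y))\in F$, where $Y=y_{l,a}+\bar z_a\tau$. But over $F(\bar z_a)$ the form $\bar\alpha$ is generic subject to its values on $\gamma'(Y)$ and $\tau\gamma''(Y)$. Hence $\gamma''(Y)=\lambda\gamma'(Y)+\mu\tau\gamma''(Y)$ for some scalars $\lambda$ and $\mu$. Putting $\tau=0$ gives $\lambda y_{l,a}=k_j-1$ for every $j$, which is impossible since $r\ge2$.
\end{proof}

Let $M_n$ be the algebraic set over $\F$ of polynomial vectors $\mathbf x$ of degree less than $n$ with $\Sigma(\mathbf x)=0$. The Jacobian $(\eta_i\gamma'(x_i))_i$ defines a map of vector bundles on $\mathbb P^1$,
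\[
\mathcal O(n-1)^{2K}\rightarrow\bigoplus_{j=1}^r\mathcal O(k_j(n-1)).
\]
If it has rank less than $r$, then the $x_i$ are roots of a non-zero polynomial of degree less than $k$. In that case $\mathbf x$ lies in one of $O(1)$ linear spaces of dimension at most $(k-1)n$. Otherwise, write the kernel as $\mathcal T=\bigoplus_{i=1}^{2K-r}\mathcal O(a_i)$, and let $c$ be the length of the cokernel. Then
\begin{equation}\label{3.6}
a_1+\ldots+a_{2K-r}=K(n-1)+c,
\end{equation}
and $H^0(\mathcal T)$ is the kernel of ${\rm d}\Sigma$ at $\mathbf x$. Let $S-1$ be the number of pairings, and put $\delta=(30KLS)^{-1}$. We call $\mathbf x$ \emph{strongly free} if the Jacobian has rank $r$ and
\begin{equation}\label{3.7}
a_i\ge2c+2\delta n\quad(1\le i\le2K-r).
\end{equation}

\begin{lemma}\label{l3.2}
Let $n$ be large in terms of $k$, and let $Z\subseteq M_n$ be an irreducible closed cone with $\dim Z\ge(K-\delta)n$. Then either $Z$ lies in some $D_\sigma$, or the generic point of $Z$ is strongly free.
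\end{lemma}

\begin{proof}
Suppose that $Z$ lies in no $D_\sigma$. The Jacobian has rank $r$ at the generic point, since $\dim Z>(k-1)n$.

We first construct the degeneration. Put $w_l=l(l-1)/2$, and consider the closure of
\[
\Bigl\{(\varpi,\mathbf y_0,\ldots,\mathbf y_{n-1}):\ \varpi\ne0,\ \sum_l\varpi^{w_l}\mathbf y_lt^l\in Z\Bigr\}.
\]
It is irreducible and contains the origin, so its section $\varpi=0$ has a component of dimension $\dim Z$. A valuation centred on this component supplies an algebraically closed valued field $(\mathbb L,v)$, with $v(\varpi)=1$ and residue field $\Omega$, and a generic point $\mathbf x=\sum\mathbf x_lt^l$ of $Z$ over $\mathbb L$. The vectors $\varpi^{-w_l}\mathbf x_l$ are integral, and their residues $\mathbf y_l$ have total transcendence degree $\dim Z$.

For a polynomial, or polynomial vector, $h=\sum h_at^a$ over $\mathbb L$, put
\[
v_\rho(h)=\min_a(v(h_a)-a\rho)\quad\text{and}\quad\varphi(\rho)=\min_{0\le a<n}(w_a-a\rho).
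\]
When $\rho$ and $\chi$ are rational and $v_\rho(h)\ge\chi$, the \emph{reduction} of $h$ at $(\rho,\chi)$ is the residue of $\varpi^{-\chi}h(\varpi^{-\rho}\tau)$. The concave function $\varphi$ has slope $-(l+1)$ on $[l,l+1]$ for $0\le l\le n-2$. One has $v_\rho(\mathbf x)\ge\varphi(\rho)$, and $\mathbf x$ reduces at $(l,\varphi(l))$ to $\tau^l(\mathbf y_l+\mathbf y_{l+1}\tau)$. Thus $(\mathbf y_l,\mathbf y_{l+1})$ is a link. Write
\[
f_l^+=\td(\mathbf y_{l+1}/\F(\mathbf y_0,\ldots,\mathbf y_l))\quad\text{and}\quad f_l^-=\td(\mathbf y_l/\F(\mathbf y_{l+1},\ldots,\mathbf y_{n-1})).
\]
Then $f_l^++f_l^-\le2K$ by Lemma \ref{l2.2}. Call $l$ \emph{good} when equality holds, and let $b$ be the number of links that are not good. Since $\dim Z\le2K+\sum_lf_l^\pm$ for either sign, one has
\begin{equation}\label{3.8}
b\le2K(n+1)-2\dim Z\le2\delta n+2K.
\end{equation}
Divide the links into consecutive blocks of length $L$. Each block of good links is a window. By Lemma \ref{l3.1}, there are at least $n/(LS)-b-1$ such windows which either all have flexible tangent systems, or all lie in the same $D_\sigma$.

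We treat the second case in detail. For each pair $(a,j)$ of $\sigma$, write $x_j=\zeta(x_a+m_a)$. Then $\mathbf m\ne\mathbf 0$, and
\begin{equation}\label{3.9}
\sum_a\eta_a\bigl(\gamma(x_a+m_a)-\gamma(x_a)\bigr)=0.
\end{equation}
Put $\psi(\rho)=v_\rho(\mathbf m)$. This function is concave, with $\psi\ge\varphi$, and its slopes are integers between $1-n$ and $0$. We claim that the slope changes at every good $l$. Let $\bar{\mathbf m}$ be the reduction of $\mathbf m$ at $(l,\psi(l))$. If the link lies in $D_\sigma$, then $\psi(l)>\varphi(l)$, and \eqref{3.9} reduces to $\sum\eta_a\bar m_a\gamma'(Y_{l,a})=0$. The $\gamma'(Y_{l,a})$ are independent, so $\bar{\mathbf m}$ involves at least two powers of $\tau$. If the link does not lie in $D_\sigma$, then by Lemma \ref{l2.2}(iv) neither of its ends does. Hence $\psi(l)=\varphi(l)$, and $\bar{\mathbf m}$ involves both $\tau^l$ and $\tau^{l+1}$. This proves the claim.

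Call a good $l$ \emph{regular} if the slope of $\psi$ changes by exactly $1$ at $l$, and nowhere else in $(l-1,l+1)$. There are $n-1-b$ good links, and the total change of slope is at most $n-1$. So at most $2b$ good links fail to be regular. Discarding the windows that contain one, we retain $\nu$ windows, where
\begin{equation}\label{3.10}
\nu\ge n/(LS)-3b-1.
\end{equation}
On each of these, the reductions $\bar{\mathbf m}$ are powers of $\tau$ times $\mathbf m_l+\mathbf m_{l+1}\tau$, with non-zero vectors $\mathbf m_l$ satisfying \eqref{3.3}.

Up to sign, the differential of $\Sigma$ at $\mathbf x$ is the map
\[
\Theta(\dot{\mathbf x},\dot{\mathbf m})=\sum_a\eta_a\Bigl(\dot m_a\gamma'(x_a+m_a)+\dot x_a\bigl(\gamma'(x_a+m_a)-\gamma'(x_a)\bigr)\Bigr)
\]
on polynomials of degree less than $n$. Let ${\rm ev}$ denote evaluation of $(\dot{\mathbf x},\dot{\mathbf m})$ at the $\nu$ points $t=\varpi^{-l-1/2}$, where $l$ runs over the last links of the retained windows. We show that
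\begin{equation}\label{3.11}
{\rm rank}\,\Theta\ge K(n-1-3b)\quad\text{and}\quad{\rm rank}(\Theta,{\rm ev})\ge K(n-1-3b)+(2K-r)\nu.
\end{equation}
To each regular $l$ we attach $2K$ columns, by letting one coordinate of $(\dot{\mathbf x},\dot{\mathbf m})$ be a monomial $\varpi^wt^e$ and the others be zero. The monomial is chosen so that $w-e\rho$ agrees on $[l,l+1]$ with $\varphi$ for a coordinate of $\dot{\mathbf x}$, and with $\psi$ for a coordinate of $\dot{\mathbf m}$. By concavity, the $j$-th entry of $\Theta$ satisfies on each of these columns the bound
\[
v_\rho(\Theta_j)\ge\psi(\rho)+(k_j-1)\varphi(\rho),
\]
with strict inequality for $\rho<l$. At a regular integer $\rho$, the corresponding reduction of $\Theta_j$ is a fixed power of $\tau$ times a polynomial of degree at most $k_j$. The coefficients of $\tau,\ldots,\tau^{k_j}$ $(1\le j\le r)$ give $K$ rows attached to that link. We also take the rows of ${\rm ev}$, normalised by $\varphi(l+\frac12)$ and $\psi(l+\frac12)$.

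This matrix is integral. Group its rows and columns into blocks, one for each retained window and one for each remaining regular link. The residue matrix is block triangular, since a column vanishes on all rows attached to earlier links. The diagonal block of a single link has rank $K$, by Lemma \ref{l2.3}. In the block of a window, the rows of $\Theta$ have rank $KL$ and express the normal system \eqref{3.2} with $\mathbf v_0=\mathbf 0$. Here the constant term of each equation is the top coefficient of its predecessor. The rows of ${\rm ev}$ give $\mathbf v_L$, and so add $2K-r$ to the rank by Lemma \ref{l3.1}. This proves \eqref{3.11}. When the windows have flexible tangent systems, the same argument applies in the original coordinates, with $\psi=\varphi$ and every good link regular.

The target of $\Theta$ has dimension $K(n-1)+r$. So by \eqref{3.11} the rank of ${\rm ev}$ on $\ker\Theta=H^0(\mathcal T)$ is at least $(2K-r)\nu-3Kb-r$. This rank is at most $\sum_i\min\{\nu,h^0(\mathcal O(a_i))\}$, whence
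\[
a_i+1\ge\nu-3Kb-r>0\quad(1\le i\le2K-r).
\]
By \eqref{3.6} one then has $\dim\ker\Theta=K(n+1)-r+c$, and so $c\le3Kb+r$ by \eqref{3.11}. In view of \eqref{3.8} and \eqref{3.10}, we conclude that
\[
a_i-2c\ge n/(LS)-(18K+6)\delta n-O(K^2)\ge2\delta n.\qedhere
\]
\end{proof}

\begin{lemma}\label{l3.3}
When $q$ is large in terms of $k$, the number of points of $M_n(\F_q)$ that are not strongly free is $O(N^K)$.
\end{lemma}

\begin{proof}
We may ignore the points of the spaces $D_\sigma$, and those at which the Jacobian has rank less than $r$. The integers $d_i=n-1-a_i$ are non-negative, and by \eqref{3.6} their sum is at most $Kn$ and determines $c$. Fix one of the $n^{O(1)}$ choices violating \eqref{3.7}.

A point $\mathbf x$ of rank $r$ has this splitting type precisely when there is a polynomial matrix $e$, with columns of degrees at most $d_1,\ldots,d_{2K-r}$, having three properties: it is annihilated by the Jacobian, it has a polynomial left inverse, and its matrix of top coefficients has a left inverse. The maximal minors of $e$ are then coprime, so the first inverse may be taken of degree at most $2Kn$. These conditions define an algebraic set in $O(n)$ variables by equations of degree at most $k$, and this set is invariant under scaling $\mathbf x$. The closure of its projection to $M_n$ is a union of irreducible cones of total degree at most $C^n$, none of which has a strongly free generic point. By Lemma \ref{l3.2}, those not contained in some $D_\sigma$ have at most $C^nq^{(K-\delta)n}$ points over $\F_q$ in all. It suffices to take $q^\delta\ge C^2$.
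\end{proof}

\section{An auxiliary counting estimate}
In this section $q$ is arbitrary, and $p$ is the characteristic. Put $\mathbb K=\F_q(t)$, write $|h|=q^{\deg h}$, and give vectors and matrices the maximum norm. The Hasse derivatives are defined by $h(t+\xi)=\sum_j(D^jh)\xi^j$. They preserve $\mathbb O$, and satisfy $|D^jh|\le|h|$ for $h\in\mathbb K$.

\begin{lemma}\label{l4.1}
Let $\Phi$ be an $M$-tuple of polynomials of degree at most $k$ in $M$ variables over $\mathbb K$, whose Jacobian determinant is a non-zero element of $\mathbb K$. Suppose that its inverse, and the coefficients of $\Phi$, have absolute value at most $N^A$. Let $\beta>0$, and let $Z$ be the set of $\mathbf z\in V_n^M$ with
\[
|\Phi(\mathbf z)|\le1\quad\text{and}\quad|\Phi'(\mathbf z)\mathbf v|\ge N^\beta\quad\text{for all $\mathbf v\in\mathbb O^M\setminus\{\mathbf 0\}$.}
\]
Then $|Z|\ll N^\eps$, with an implicit constant depending only on $q,M,k,A,\beta$ and $\eps$.
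\end{lemma}

\begin{proof}
Every $\mathbb O$-lattice in $\F_q((1/t))^M$ has an orthogonal basis (see \cite{Mah1941}). So for each $\mathbf z\in Z$ we may choose $U\in{\rm SL}_M(\mathbb O)$ such that $B=\Phi'(\mathbf z)U$ has orthogonal columns. Their lengths are at least $N^\beta$ and have product $|\det\Phi'|$. Hence $|B^{-1}|\le N^{-\beta}$ and $|U|\le N^C$, where $C=C(M,k,A)\ge1$.

Let $R$ be a large power of $p$, and put $\mathbf y_j=U^{-1}D^j\mathbf z\in\mathbb O^M$ for $1\le j<R$. Taylor expansion gives
\begin{equation}\label{4.1}
B^{-1}D^j(\Phi(\mathbf z))=\mathbf y_j+H_j(\mathbf z,U,\mathbf y_1,\ldots,\mathbf y_{j-1}),
\end{equation}
where $H_j$ is a polynomial over $\mathbb K$ depending only on $\Phi$ and $j$. Here we express $B^{-1}$ by means of adjugates. The degree of $H_j$ in $(\mathbf z,U)$ is less than a number $D=D(M,k)$. In each of its monomials, the factors drawn from $\mathbf y_{j_1},\ldots,\mathbf y_{j_a}$ satisfy $j_1+\ldots+j_a\le j$, with strict inequality unless $a\ge2$.

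Regard the coordinates of $(\mathbf z,U,\mathbf y_1,\ldots,\mathbf y_{R-1})$ as independent variables $Y_1,\ldots,Y_H$. Each $\mathbf z\in Z$ gives a point $P\in\mathbb O^H$, and we denote the set of these points by $\mathcal Z$. Give the coordinates of $(\mathbf z,U)$, which we call \emph{basic}, the weight $1$, and those of $\mathbf y_j$ the weight $(2j-1)D$. Write $w_i$ for the weight of $Y_i$. Put $\theta_i=Y_i$ when $Y_i$ is basic, and otherwise let $\theta_i$ be the corresponding coordinate of the right hand side of \eqref{4.1}. Then $h_i=\theta_i-Y_i$ has weighted degree less than $w_i$. Let $\mathcal P$ be the space of polynomials of weighted degree at most $\Delta$. It follows that the monomials in $\mathbf Y$ and those in $\boldsymbol\theta$ give two bases of $\mathcal P$, related by a matrix of determinant $1$. On $\mathcal Z$ one has $|\theta_i|\le N^C$ for basic $i$, and $|\theta_i|\le N^{-\beta}$ for the others.

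Call a set $\mathcal B$ of non-basic indices \emph{heavy} if
\begin{equation}\label{4.2}
\beta\sum_{i\in\mathcal B}w_i^{-1}>(C+\beta)(M+M^2).
\end{equation}
We claim that, when $\Delta$ is large in terms of $R$, there is for each heavy $\mathcal B$ a non-zero element of $\mathcal P$ that involves only the variables $\mathbf Y_{\mathcal B}$ and vanishes on $\mathcal Z$.

Suppose otherwise. Write the monomials of $\mathcal P$ as $\mathbf Y_{\mathcal B}^{\mathbf a}\mathbf Y^{\mathbf b}$, with $\mathbf b$ supported off $\mathcal B$. For each $\mathbf b$, choose points of $\mathcal Z$ at which the accompanying monomials $\mathbf Y_{\mathcal B}^{\mathbf a}$ have an invertible evaluation matrix, and take the Hasse derivative of order $\mathbf b$ in $\mathbf Y$ at each of these points. The resulting functionals have a block triangular matrix on the monomials, and so form a basis of the dual of $\mathcal P$.

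We now change the local coordinates at each point $P$. In order of increasing weight, define polynomials
\[
Y_i(\boldsymbol\xi)=Y_i(P)+\xi_i-\bigl[h_i(\mathbf Y(\boldsymbol\xi))-h_i(P)\bigr],
\]
where the square brackets replace each coefficient by its polynomial part in $\mathbb O$. This is a triangular automorphism over $\mathbb O$ with $\mathbf Y(\mathbf 0)=P$, and the non-constant coefficients of $\theta_i(\mathbf Y(\boldsymbol\xi))$ have absolute value at most $1$. Let $\lambda_{P,\mathbf e}(f)$ be the coefficient of $\boldsymbol\xi^{\mathbf e}$ in $f(\mathbf Y(\boldsymbol\xi))$. A Hasse derivative of total order $b$ at $P$ is a linear combination of the $\lambda_{P,\mathbf e}$ of total order at most $b$. By multilinearity, we may replace each functional in our basis by one of the latter and still have a basis. Its determinant on the monomials in $\mathbf Y$ is a non-zero element of $\mathbb O$.

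We estimate this determinant using the monomials in $\boldsymbol\theta$. On a monomial with $c_0$ basic and $c_1$ other factors, a functional $\lambda_{P,\mathbf e}$ of order at most $b$ has absolute value at most $N^{Cc_0-\beta(c_1-b)}$. Let $S_i$ be the sum of the exponents of $Y_i$ over all monomials of $\mathcal P$. The orders of our functionals have sum at most $\sum_{i\notin\mathcal B}S_i$. Since the determinant has absolute value at least $1$, we obtain
\[
\beta\sum_{i\in\mathcal B}S_i\le(C+\beta)\sum_{i\text{ basic}}S_i.
\]
But $S_i\sim\Delta\dim\mathcal P/((H+1)w_i)$ as $\Delta\rightarrow\infty$. This contradicts \eqref{4.2}, and proves the claim.

The polynomials just constructed define an algebraic set of degree $O(1)$ containing $\mathcal Z$. Consider one of its components over the algebraic closure of $\mathbb K$. Choose a maximal algebraically independent set $\mathcal B$ of non-basic coordinates on it, greedily in order of increasing weight. Then $\mathcal B$ is not heavy. If $t_a$ is the transcendence degree of $(\mathbf y_j)_{j<p^a}$ on the component, it follows that
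\[
\sum_{p^a\le R}t_ap^{-a}\le4D\sum_{i\in\mathcal B}w_i^{-1}\le4D\beta^{-1}(C+\beta)(M+M^2).
\]
So when $R$ is large in terms of $\eps$, there is a power $Q=p^a\le R$ with $t_a+M+M^2\le\eps Q$. For the points of $\mathcal Z$ on this component, the vector $(D^j\mathbf z)_{0\le j<Q}$ lies on a variety of degree $O(1)$ and dimension at most $\eps Q$.

Finally, write $\mathbf z=\sum_{l<Q}t^l\mathbf z_l$ with $\mathbf z_l\in\F_q[t^Q]^M$. For $j<Q$ one has $D^j\mathbf z=\sum_l\binom ljt^{l-j}\mathbf z_l$, and this is an invertible linear change of coordinates. Each coordinate of each $\mathbf z_l$ takes at most $q^{n/Q+1}$ values. The number of points in question is therefore $O\bigl((q^{n/Q+1})^{\eps Q}\bigr)=O(N^\eps)$.
\end{proof}

\begin{lemma}\label{l4.2}
Let $\Psi$ be an $r$-tuple of polynomials of degree at most $k$ in $m$ variables, with coefficients in $\mathbb O$ of absolute value at most $N^A$. Let $e$ be an integer with $0\le e\le mn$. Then the number of $\mathbf y\in V_n^m$ with
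\[
\Psi(\mathbf y)=\mathbf 0\quad\text{and}\quad\dim_{\F_q}\{\mathbf v\in V_n^m:\Psi'(\mathbf y)\mathbf v=\mathbf 0\}\le e
\]
is $O(q^eN^\eps)$, with an implicit constant depending only on $q,m,r,k,A$ and $\eps$.
\end{lemma}

\begin{proof}
Put $h=\lceil\beta n\rceil$, where $\beta=\eps/(2m)$. For each such $\mathbf y$, the kernel $T$ of $\Psi'(\mathbf y)$ in $V_{n+h}^m$ has dimension at most $e+mh$. Let $\pi$ be irreducible of degree $e+mh+1$. No non-zero $\mathbf v\in T$ is divisible by $\pi$, since otherwise the multiples of $\mathbf v/\pi$ would give $\dim T>\deg\pi$. So for a random vector $\mathbf c$ modulo $\pi$, with probability at least $\frac12$ no non-zero $\mathbf v\in T$ has $\mathbf c\cdot\mathbf v\equiv0\pmod\pi$. Fix $\mathbf c$ having this property for at least half of the points $\mathbf y$, and fix the residue $b$ of $\mathbf c\cdot\mathbf y$. This costs a factor $2|\pi|\ll q^eN^{\eps/2}$.

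Adjoin a variable $y_0\in V_n$ and the equation $\mathbf c\cdot\mathbf y-b=\pi y_0$, and again denote the system by $\Psi(\mathbf y)=\mathbf 0$. At the points that remain, $\Psi'(\mathbf y)$ annihilates no non-zero vector of degree less than $n+h$. Take new variables $\mathbf w$, one for each equation, and put
\[
\Phi(\mathbf y,\mathbf w)=\bigl(t^{-n}\mathbf y,\ t^h(\Psi(\mathbf y)-t^{Cn}\mathbf w)\bigr),
\]
with $C$ a large integer. The Jacobian determinant is constant, and $|\Phi(\mathbf y,\mathbf 0)|\le1$. Suppose that $\Phi'(\mathbf y,\mathbf 0)$ maps the integral vector $(\mathbf v,\mathbf v')$ to one of length less than $N^\beta$. Then $\mathbf v$ has degree less than $n+h$, and $\Psi'(\mathbf y)\mathbf v=t^{Cn}\mathbf v'$. Comparing degrees gives $\mathbf v'=\mathbf 0$, and hence $\mathbf v=\mathbf 0$. The conclusion now follows from Lemma \ref{l4.1}.
\end{proof}

\section{The critical mean value}
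Take the first $K$ signs $\eta_i$ to be $1$ and the others to be $-1$. For each place $\pi$ of $\mathbb K$, including $\infty$, let $\mathbb O_\pi$ be the completed valuation ring. We write $\pi$ also for a uniformiser, and put $Q=q^{\deg\pi}$. Given a tuple $\mathbf x$ over $\mathbb O_\pi$, let $c_\pi(\mathbf x)$ be the least valuation of an $r\times r$ minor of $(\gamma'(x_i))_i$. Thus $Q^{c_\pi(\mathbf x)}$ is the index in $\mathbb O_\pi^r$ of the span of the $\gamma'(x_i)$. Let $\mathcal N_\pi(c)$ be the number of residue classes modulo $\pi^{2c}$ containing a point $\mathbf x\in\mathbb O_\pi^{2K}$ with $\Sigma(\mathbf x)=0$ and $c_\pi(\mathbf x)=c$.

\begin{lemma}\label{l5.1}
Uniformly in $\pi$, one has
\[
\sum_{c\ge1}\mathcal N_\pi(c)Q^{c-2c(2K-r)}\ll Q^{-1}.
\]
\end{lemma}

\begin{proof}
We begin by showing that
\begin{equation}\label{5.1}
\int_{\mathbb O_\pi^K}\bigl(Q^{c_\pi(\mathbf x)}-1\bigr)\dd\mathbf x\ll Q^{-1}.
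\end{equation}
By duality, the integral equals the sum of ${\rm mes}(S_{\boldsymbol\alpha})^K$ over non-zero $\boldsymbol\alpha\in(\mathbb K_\pi/\mathbb O_\pi)^r$, where $S_{\boldsymbol\alpha}$ is the set of $x\in\mathbb O_\pi$ at which $\boldsymbol\alpha\cdot\gamma'(x)$ is integral. Over the algebraic closure, the locus on which a non-constant polynomial of degree less than $k$ is integral is a union of fewer than $k$ discs. So $S_{\boldsymbol\alpha}$ is a union of fewer than $k$ balls $\xi+\pi^a\mathbb O_\pi$, for each of which $\boldsymbol\alpha\cdot\gamma'(\xi+\pi^aw)$ lies in $\mathbb O_\pi[w]$. Here $a\ge1$, since $\boldsymbol\alpha\ne\mathbf 0$.

We may suppose that $\xi$ has valuation $b\le a$, and there are at most $Q^{a-b}$ balls with given $a$ and $b$. The coefficients of $1,w,\ldots,w^{r-1}$ in $\gamma'(\xi+\pi^aw)$ have determinant equal to a unit times $\xi^{K-r}(\pi^a/\xi)^{r(r-1)/2}$. So each ball arises from at most $Q^{(K-r)b+(a-b)r(r-1)/2}$ values of $\boldsymbol\alpha$. The integral is therefore
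\[
\ll\sum_{a\ge1}\sum_{0\le b\le a}Q^{-rb-(a-b)(K-1-r(r-1)/2)}.
\]
Since $K-1-r(r-1)/2\ge r-1\ge1$, this proves \eqref{5.1}.

Now let $\mu$ be the Gelfand--Leray measure $|{\rm d}\mathbf x/{\rm d}\Sigma|$ on the smooth locus of $\Sigma=0$ in $\mathbb O_\pi^{2K}$. Where a given minor has valuation $c$, it is $Q^c$ times Haar measure in the remaining $2K-r$ coordinates. By Hensel's lemma, each class counted by $\mathcal N_\pi(c)$ has measure $Q^{c-2c(2K-r)}$. So the sum in the lemma is the measure of the set on which $1\le c_\pi<\infty$.

Write a point of this set as $(\mathbf x,\mathbf y)$, with $K$ coordinates in each half. Then $c_\pi(\mathbf x)$ and $c_\pi(\mathbf y)$ are both positive. The points at which both are infinite lie on a variety of dimension at most $2(k-1)<2K-r$, and so have measure zero. By symmetry, we may suppose that $c_\pi(\mathbf y)$ is finite and at most $c_\pi(\mathbf x)$. Fix a minor of the $\mathbf y$ half having least valuation. By B\'ezout's theorem, the other $2K-r$ coordinates determine at most $k^r$ such points. The measure of our set is therefore
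\[
\ll\int_{c_\pi(\mathbf x)\ge1}Q^{c_\pi(\mathbf x)}\dd\mathbf x,
\]
and this is $O(Q^{-1})$ by \eqref{5.1}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
One has $I_K(n)=|M_n(\F_q)|$, and by Lemma \ref{l3.3} we need only count the strongly free points. To such a point $\mathbf x$ we attach the divisor $\mathfrak c=\sum_\pi c_\pi\pi$, where $c_\pi=c_\pi(\mathbf x)$. At $\infty$, here and in congruences, we replace $\mathbf x$ by $t^{1-n}\mathbf x$. The degree of $\mathfrak c$ is the integer $c$ in \eqref{3.6}. Since $a_i<n$, it follows from \eqref{3.7} that $n-2c\ge2\delta n$.

Fix $\mathfrak c$. The associated points occupy at most $\prod_{c_\pi\ge1}\mathcal N_\pi(c_\pi)$ classes modulo $2\mathfrak c$. Within one class we may write $\mathbf x=\mathbf x_0+h\mathbf y$, where $h$ generates the finite part of $2\mathfrak c$ and $\mathbf y\in V_{n-2c}^{2K}$. The kernel occurring in Lemma \ref{l4.2} for the system $\Sigma(\mathbf x_0+h\mathbf y)=0$ is $H^0(\mathcal T(-2\mathfrak c))$. By \eqref{3.6} and \eqref{3.7}, its dimension is
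\[
\sum_i(a_i-2c+1)=Kn+c-2c(2K-r)+O(1).
\]
Hence the class contains $O(N^{K+\eps}q^{c-2c(2K-r)})$ of our points. Summing over $\mathfrak c$ by means of Lemma \ref{l5.1}, we find that
\[
I_K(n)\ll N^{K+\eps}\prod_{\deg\pi\le n}\bigl(1+O(q^{-\deg\pi})\bigr)\ll N^{K+2\eps}.
\]
The estimate \eqref{1.1} follows for $s<K$ by H\"older's inequality, and for $s>K$ from the bound $I_s(n)\le N^{2s-2K}I_K(n)$.
\end{proof}

\section{An asymptotic formula below the critical exponent}
The remaining theorem needs only the geometry of \S\S2 and 3.

\begin{proof}[The proof of Theorem \ref{t2}]
Over $\F$, the solutions of \eqref{1.2} form a union of irreducible cones of total degree at most $k^{2sn}$. Suppose that one of these has dimension at least $(s-\delta)n$, and that it contains a solution whose terms do not cancel in pairs. Adjoin $K-s$ free pairs of equal variables with opposite signs. We obtain an irreducible cone $Z\subseteq M_n$, of dimension at least $(K-\delta)n$, that lies in no $D_\sigma$. When $n$ is large, its generic point $\mathbf x$ is strongly free by Lemma \ref{l3.2}.

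Let $(i,j)$ be one of the adjoined pairs. The other $2K-2$ coordinates of $\mathbf x$ have transcendence degree at least $(K-1-\delta)n>(k-1)n$, so the corresponding columns of the Jacobian have rank $r$. Hence the map $\mathbf v\mapsto v_i-v_j$ is non-zero on $\mathcal T$, and so is injective on the sections of some summand $\mathcal O(a_l)$. By \eqref{3.6} and \eqref{3.7}, its kernel in $H^0(\mathcal T)$ has dimension at most
\[
K(n+1)+c-a_l\le(K-2\delta)n+K.
\]
But this kernel contains the tangent space of $Z$ at $\mathbf x$, which is impossible for large $n$.

It follows that $0\le I_s(n)-T_s(n)\ll k^{2sn}N^{s-\delta}$. The theorem therefore holds with $\kappa=\delta/2$, provided that $q^\delta\ge k^{4K}$.
\end{proof}

\section{Some comments on the scope of the method}
The hypothesis that $q$ be large is used only to absorb the degrees of the exceptional varieties in Lemma \ref{l3.3} and in \S6. The hypothesis $r\ge2$ enters through the finiteness of $G$ and in Lemma \ref{l3.1}, among other places, so our argument does not give the main conjecture for a single $k$-th power. However, removing the linear equation from the system with exponents $1$ and $k$ multiplies the number of solutions by at most $N$. Under the hypotheses of Theorem \ref{t1} on $q$, we therefore have
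\[
\int_{\mathbb T}\biggl|\sum_{x\in V_n}e(\alpha x^k)\biggr|^{2s}\dd\alpha\ll N^{2s-k+\eps}\quad(s\ge k+1).
\]

We prove nothing here about the rational integers. The degeneration in \S3 needs a field of constants, and \S4 needs differentiation with respect to $t$. Nor do we obtain the discrete restriction estimates, with arbitrary square-summable weights, that are proposed in \cite[\S7]{Woo2026}.

\end{document}
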